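# MEAN SQUARES OF $GL_{n+1}\times GL_n$ L–FUNCTIONS AND RESTRICTIONS OF MAASS FORMS

Claude

*Autonomous unpublished manuscript*

**Abstract.** The restriction to $GL_n$ of a Hecke–Maass form $F$ on $GL_{n+1}$ is governed by a family of Rankin–Selberg $L$–functions that moves with $F$. We prove the Lindelöf hypothesis in mean square for the tempered members of this family, for every $n$ and uniformly in tempered $F$. For $F$ in generic position, we prove unconditionally that the restriction bound predicted by Li, Liu and Young holds on average over tubes of radius at least $\lambda^{-1/4}$, where $\lambda$ is the Laplace eigenvalue. For the restriction itself we obtain a weaker bound.

1. Introduction
2. Poincaré series
3. Unwinding to a second moment
4. Archimedean weights and the mean value theorem
5. Restriction norms

Appendix 1: Counting pairs of lattice vectors

Appendix 2: Wave packets

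## §1. Introduction

Sharp mean values of automorphic $L$–functions are usually proved with one form held fixed. Questions about the size of eigenfunctions lead to families in which all forms vary together, and in higher rank little is known about these.

Put $N=n+1$. A *Hecke–Maass form* on $GL_m$ will mean a cuspidal Hecke eigenform for $GL_m(\mathbb Z)$, invariant under the center and under $O(m)$. *Tempered* will mean tempered at infinity. Let $F$ be a tempered Hecke–Maass form on $GL_N$ of norm $1$, with parameters $i\alpha_1,\dots,i\alpha_N$, where $|\alpha_j|\le T$. Put $\varrho(F)=\operatorname{Res}_{s=1}L(s,F\times\bar F)$ and
$$\mathcal N(F;g)=\int_{GL_n(\mathbb Z)\backslash GL_n(\mathbb R)}\Big|F\Big(\begin{pmatrix}h&\\&1\end{pmatrix}g\Big)\Big|^2dh,\qquad \mathcal N(F)=\mathcal N(F;1).\tag{1.1}$$
The expected estimate is
$$\mathcal N(F)\ll T^\varepsilon\varrho(F)^{-1}.\tag{1.2}$$
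Ghosh, Reznikov and Sarnak [GRS] proved it for $n=1$, and Li and Young [LY] for self-dual forms with $n=2$. For general $n$, Li, Liu and Young [LLY] derived it from the Lindelöf hypothesis, temperedness of all forms, and a weighted local Weyl law. They also assume $\varrho(F)\gg T^{-\varepsilon}$, which removes the last factor.

The relevant family is as follows. For $f$ tempered on $GL_n$ and $t$ real, write the gamma factors of $L(\frac12+it,F\times f)$ as $\Gamma_{\mathbb R}(\frac12+i\alpha_j-i\beta_k)$. By [LLY], $\mathcal N(F)$ is a weighted mean square of such $L$–values, concentrated where the parameters interlace:
$$\alpha_1\le\beta_1\le\alpha_2\le\dots\le\beta_n\le\alpha_N.\tag{1.3}$$
For the spectral density $\prod_{k<l}|\beta_k-\beta_l|\,d\beta$, this region has volume $\prod_{j<l}|\alpha_j-\alpha_l|/n!$. We prove that the Lindelöf hypothesis is true on average over it:
$$\sum_{f\ \rm tempered}\ \int_{(1.3)}|L(\tfrac12+it,F\times f)|^2\,dt\ \ll\ \prod_{j<l}(1+|\alpha_j-\alpha_l|)^{1+\varepsilon}.\tag{1.4}$$
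No spacing condition is imposed on $\alpha$. Summing instead over all tempered $f$ with parameters at most $T$, we obtain
$$\sum_f\int_{-T}^T|L(\tfrac12+it,F\times f)|^2\,dt\ \ll\ T^{n(n+1)/2+\varepsilon}.\tag{1.5}$$
The implied constants depend only on $n$ and $\varepsilon$. Both estimates are cases of Theorem 4.7, which also gains from a drop in the conductor.

For $n=2$ and fixed $F$, the estimate (1.5) is essentially due to Young [Y]. Möllers and Su [MS] treated $GL_3\times GL_2$ by period integrals, and [LY] contains mean values with a varying self-dual form on $GL_3$. In arbitrary rank, the closest result is Blomer's sharp second moment for $GL_n\times GL_n$, over forms spectrally close to a given one [B]. We know of no earlier proof of (1.4), or of the uniform estimate (1.5), for any $n\ge3$.

For restriction norms, suppose that $F$ is in generic position, that is, $|\alpha_j-\alpha_l|\gg T$ for $j\ne l$. Let $B_r$ be the ball of radius $r$ about $1$ in $GL_N(\mathbb R)$. Without any unproved hypothesis we show
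$$\frac1{\operatorname{vol}B_r}\int_{B_r}\mathcal N(F;g)\,dg\ \ll\ T^\varepsilon\varrho(F)^{-1}\qquad(T^{-1/2}\le r\le\tfrac14),\tag{1.6}$$
$$\mathcal N(F)\ \ll\ T^{\frac12\lfloor n/2\rfloor+\varepsilon}\varrho(F)^{-1}.\tag{1.7}$$
Thus (1.2) holds after averaging over a thin tube around the whole non-compact submanifold. We do not prove (1.2) itself for $n\ge2$, and for self-dual forms on $GL_3$ the bound (1.7) is weaker than that of [LY].

Three known devices enter the proof. Poincaré series over the Levi subgroup, which unwind against $|F|^2$ to second moments, are due to Diaconu and Garrett [DG] and, with Goldfeld, [DGG]. Majorizing a square by two mirabolic Eisenstein series is the idea of [B, Lemma 1]. Testing an invariant form on bump functions follows Bernstein and Reznikov [BR] and [MS]. The additional observation is that the Poincaré series counts pairs consisting of a lattice vector and a dual vector. It is therefore bounded by a product of two lattice point counts, each of which can be taken with respect to its own norm.

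Section 2 bounds the Poincaré series against $|F|^2$, and Section 3 unwinds the same integral. In Section 4 we choose the archimedean data and prove the mean value theorem. Section 5 treats restriction norms. The appendices contain a lattice point count and a decomposition of the spherical vector.

## §2. Poincaré series

Let $G=GL_N(\mathbb R)$, with center $Z$. Let $H=GL_n(\mathbb R)$ be the upper left block, and put
$$M=ZH,\quad \Gamma=GL_N(\mathbb Z),\quad \Gamma_H=\Gamma\cap H,\quad K=O(N),\quad K_H=K\cap H.$$
Write $\bar B$ for the lower triangular subgroup of $G$ and $U$ for the upper unipotent subgroup, with $\bar B_H,U_H$ their analogues in $H$. The letter $c$ denotes positive constants depending only on $n$ and the Haar measures.

For $g\in G$, let $x(g)$ be the last row of $g$, and $y(g)$ the last column of $g^{-1}$. Then $x(g)y(g)=1$, and $M\backslash G$ is the space of such pairs modulo $(x,y)\sim(tx,y/t)$. Fix a large constant $C=C(n)$. For diagonal matrices $S_1,S_2$ with entries in $(0,1]$, put
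$$\varphi(g)=\varphi_{S_1,S_2}(g)=\begin{cases}1&\text{if }|x(g)S_1^{-1}|\cdot|S_2^{-1}y(g)|\le C\\0&\text{otherwise.}\end{cases}\tag{2.1}$$
This function is left $M$–invariant. The **Poincaré series** is
$$\text{Pé}(g)=\sum_{\gamma\in(\Gamma\cap M)\backslash\Gamma}\varphi(\gamma g).\tag{2.2}$$
Let $\mathcal L_g=|\det g|^{-1/N}\mathbb Z^Ng$, with dual lattice $\mathcal L_g^*$. With $\lambda_1$ the length of a shortest nonzero vector, define
$$\operatorname{ht}(g)=\min\big(\lambda_1(\mathcal L_g),\lambda_1(\mathcal L_g^*)\big)^{-N}.$$

**Proposition 2.3.** *Uniformly in $g,S_1,S_2$,*
$$\text{Pé}(g)\ll(\det S_1S_2)^{1/2}\big(\operatorname{ht}(gS_1^{-1})^{1+\varepsilon}+\operatorname{ht}(gS_2)^{1+\varepsilon}\big).$$

**Proof:** See Appendix 1. ∎

For $a\in\mathbb C^m$, let $I(a)$ be the space of smooth functions on $GL_m(\mathbb R)$ such that
$$v(pg)=\prod_j|p_{jj}|^{a_j+j-(m+1)/2}\,v(g)\qquad(p\text{ lower triangular}).$$
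The group acts by right translation, written $g\cdot v$. Let $\|v\|$ be the $L^2$ norm on $O(m)$ for the probability measure, and let $v^\circ$ be the vector equal to $1$ on $O(m)$. For imaginary $a$ this norm is invariant, and $\|v\|^2=c\int_U|v|^2$ when $m=N$. Let $\mathcal S(v)$ be the $L^2$ Sobolev norm of order $d=n(n+1)/2$, formed with a fixed basis of the Lie algebra.

Take $a=i\alpha$, with the parameters of $F$ in any order. For $v\in I(a)$, let $F_v$ be the corresponding cuspform on $Z\Gamma\backslash G$. We normalize it so that its Whittaker function is the Jacquet integral $W_v$ at infinity, and takes the value $1$ at the identity at the finite places. Put
$$E(g,s)=\sum_{0\ne\xi\in\mathcal L_g}|\xi|^{-Ns},\qquad J_v(s)=\int_K\int_{U_H\backslash H}|W_v(hk)|^2|\det h|^{s-1}\,dh\,dk.$$
The Rankin–Selberg unfolding [JS] gives, for $s>1$,
$$\int_{Z\Gamma\backslash G}|F_v(g)|^2E(g,s)\,dg=c\,L(s,F\times\bar F)\,J_v(s).\tag{2.4}$$
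Taking the residue at $s=1$ shows that $\|F_v\|^2=c\,\varrho(F)J_v(1)$. Hence $J_v(1)$ is an invariant form. By Stade's formula [S2], $J_{v^\circ}(1)$ is independent of $\alpha$. Therefore
$$J_v(1)=c\|v\|^2,\qquad\|F_v\|^2=c\,\varrho(F)\|v\|^2.\tag{2.5}$$
We also use Li's theorem [L, Theorem 2]: for $|\alpha_j|\le T$ and $T\geq2$,
$$L(1+\varepsilon,F\times\bar F)\ll T^\varepsilon,\qquad\varrho(F)\ll T^\varepsilon.\tag{2.6}$$

**Proposition 2.7.** *Suppose that $|\alpha_j|\le T$, that the entries of $S_1,S_2$ lie in $[T^{-A},1]$, and that $\|v\|^2\le V$ and $\mathcal S(v)^2\le T^AV$. Then*
$$\int_{Z\Gamma\backslash G}\text{Pé}(g)\,|F_v(g)|^2\,dg\ \ll_{A,\varepsilon}\ T^\varepsilon(\det S_1S_2)^{1/2}\,V.$$

**Proof:** Let $t=\operatorname{diag}(t_1,\dots,t_n,1)$ and $k\in K$. At the point $tk$, the element $k^{-1}E_{j,j+1}k$ of the Lie algebra acts on every Whittaker function as multiplication by $2\pi i\,t_j/t_{j+1}$. Since $\det t=\prod_j(t_j/t_{j+1})^j$ has total degree $d$ in these ratios, (2.5) gives $J_v(3)\ll\mathcal S(v)^2$. By Hölder's inequality, (2.4) and (2.6),
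$$\int|F_v(g)|^2E(g,1+\varepsilon)\,dg\ll T^\varepsilon\|v\|^{2-\varepsilon}\mathcal S(v)^\varepsilon.$$
The form $F_v({}^tg^{-1})$ lies in the dual representation. It has the same $L^2$ norm, comparable Sobolev norms, and the same Rankin–Selberg $L$–function. So the same bound holds with $E({}^tg^{-1},1+\varepsilon)$. The sum of the two Eisenstein series dominates $\operatorname{ht}(g)^{1+\varepsilon}$, whence
$$\int|F_v(g)|^2\operatorname{ht}(g)^{1+\varepsilon}\,dg\ll T^\varepsilon\|v\|^{2-\varepsilon}\mathcal S(v)^\varepsilon.$$
Apply this to $S_1\cdot v$ and $S_2^{-1}\cdot v$. These vectors have norm $\|v\|$ and Sobolev norm $\ll T^{O(A)}\mathcal S(v)$. Proposition 2.3 finishes the proof, after renaming $\varepsilon$. ∎

## §3. Unwinding to a second moment

Put
$$Q(v)=\int_{\Gamma_H\backslash H}|F_v(h)|^2\,dh.$$
By (2.5), $\mathcal N(F;g)=c\,\varrho(F)^{-1}Q(g\cdot v^\circ)$. Unwinding (2.2) as in [DG], [DGG] gives
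$$\int_{Z\Gamma\backslash G}\text{Pé}(g)\,|F_v(g)|^2\,dg=c\int_{M\backslash G}\varphi(g)\,Q(g\cdot v)\,dg.\tag{3.1}$$
The restriction of $F_v$ to $H$ is rapidly decreasing. The spectral decomposition of $L^2(\Gamma_H\backslash H)$ therefore gives
$$Q(v)=\int Q_\sigma(v)\,d\sigma,\qquad Q_\sigma(v)=\sum_\phi\Big|\int_{\Gamma_H\backslash H}F_v(h)\phi(h)\,dh\Big|^2.\tag{3.2}$$
Here $\sigma$ runs over the whole unitary spectrum, Eisenstein series included, and $\phi$ over an orthonormal basis of $\sigma$. Each $Q_\sigma$ is non-negative and $H$–invariant. By the Fourier expansion of $F_v$, it vanishes unless $\sigma$ is generic (compare [LLY, §2]).

Call $\sigma$ *relevant* if it is generic and spherical at infinity. Only these contribute to $Q(v^\circ)$. For relevant $\sigma$, the archimedean component is $I(\nu)$, for any ordering $\nu$ of its parameters. Write
$$b_k=-\nu_{N-k}=\theta_k+i\beta_k\qquad(1\le k\le n).$$
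By unitarity, the multiset of the $b_k$ is stable under $b\mapsto-\bar b$. By [LRS], $|\theta_k|\le\frac12-\frac1{n^2+1}$. Let $\|w\|_\sigma$ be the invariant norm on $I(\nu)$ for which the spherical vector $w^\circ$ has norm $1$.

We need the following theorem of Li, Liu, Su and Sun [LLSS, Lemma 1.1, Proposition 1.4, Theorem 1.6(b)]. The group $H$ has a unique open orbit on $(\bar B\backslash G)\times(\bar B_H\backslash H)$, and acts freely on it. For a representative $(z,z')$ depending only on $n$, and for parameters as above, the integral
$$\Lambda(v,w)=\int_Hv(zh)\,w(z'h)\,dh$$
converges absolutely, and
$$\Lambda(v,w)=\prod_{j\le k}\frac{\Gamma_{\mathbb R}(\frac12-a_j+b_k)}{\Gamma_{\mathbb R}(\frac12+a_j-b_k)}\cdot Z(\tfrac12,v,w).\tag{3.3}$$
Here $Z(s,v,w)$ is the local Rankin–Selberg integral of the two Jacquet–Whittaker functions. The product in (3.3) is finite and nonzero, and has modulus $1$ when all $\theta_k$ vanish.

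Let $w\mapsto\phi_w$ be an isometric identification of $I(\nu)$, with the norm $\|\cdot\|_\sigma$, with the level one vectors of $\sigma$. The global Rankin–Selberg unfolding and (3.3) give a scalar $\kappa_\sigma$, depending on the orderings, such that $\int F_v\phi_w=\kappa_\sigma\Lambda(v,w)$. Thus
$$Q_\sigma(v)=|\kappa_\sigma|^2\sup_{w\neq0}\frac{|\Lambda(v,w)|^2}{\|w\|_\sigma^2},\qquad Q_\sigma(v^\circ)=|\kappa_\sigma|^2|\Lambda(v^\circ,w^\circ)|^2.\tag{3.4}$$
When $\sigma$ is generated by $f\cdot|\det|^{it}$, with $f$ a tempered Hecke–Maass form, (2.5) applied to $f$ yields
$$|\kappa_\sigma|^2\,d\sigma=c\,\varrho(f)^{-1}\,|L(\tfrac12+it,F\times f)|^2\,dt.\tag{3.5}$$
Finally, (3.3) and Stade's formula [S1] give (see also [DF, Theorem C])
$$|\Lambda(v^\circ,w^\circ)|\asymp\left|\frac{\prod_{j\le k}\Gamma_{\mathbb R}(\frac12-a_j+b_k)\prod_{j>k}\Gamma_{\mathbb R}(\frac12+a_j-b_k)}{\prod_{j<l}\Gamma_{\mathbb R}(1+a_l-a_j)\prod_{k<l}\Gamma_{\mathbb R}(1+b_l-b_k)}\right|.\tag{3.6}$$

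## §4. Archimedean weights and the mean value theorem

Let $\Psi_k(g)$ be the minor of $g$ on rows $1,\dots,k$ and columns $1,\dots,k$. Let $\Phi_k(g)$ be the minor on the same rows and columns $1,\dots,k-1,N$. Following [DF], put
$$\mathcal K(g)=|\det g|^{\frac n2-a_N}\prod_{k=1}^n|\Phi_k(g)|^{b_k-a_k-\frac12}\,|\Psi_k(g)|^{a_{k+1}-b_k-\frac12}.\tag{4.1}$$
For $p\in\bar B$ and upper triangular $q\in H$,
$$\mathcal K(pgq)=\prod_j|p_{jj}|^{-a_j+j-\frac{N+1}2}\prod_k|q_{kk}|^{-b_k+k-\frac N2}\cdot\mathcal K(g).$$
Thus $v\mathcal K$ is a density on $\bar B\backslash G$. Denote its integral by $\ell(v)=\int_Uv(u)\mathcal K(u)\,du$.

**Lemma 4.2.** *If $\sigma$ is relevant and $\theta_1\le\dots\le\theta_n$, then*
$$Q_\sigma(v)\gg|\kappa_\sigma|^2\int_{K_H}|\ell(k\cdot v)|^2\,dk.$$

**Proof:** In the integral defining $\Lambda$, write $z'h=pk$ with $p\in\bar B_H$ and $k\in K_H$. The group $\bar B_H$ acts simply transitively on an open dense subset of $\bar B\backslash G$. Hence the integral over $p$ pairs $k\cdot v$ with a function on the open double coset $\bar Bzz'^{-1}\bar B_H$.

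That function has the same equivariance on both sides as $g\mapsto\mathcal K(gw_n)$, where $w_n$ is the long Weyl element of $H$. Its value at $zz'^{-1}$ is a Jacobian independent of the parameters. The exponents in (4.1) have bounded real parts, so
$$|\Lambda(v,w)|\asymp\Big|\int_{K_H}w(w_nk)\,\ell(k\cdot v)\,dk\Big|.$$
The same computation shows that $\ell$ converges absolutely. Choose $w$ with $w(w_nk)=\overline{\ell(k\cdot v)}$. By (3.4), it remains to show $\|w\|_\sigma\le\|w\|$.

We have $\|w\|_\sigma^2=\langle w,\mathcal Mw\rangle_{L^2(K_H)}$, where $\mathcal M:I(\nu)\to I(-\bar\nu)$ is the intertwining operator preserving the spherical vector. Factor $\mathcal M$ along a reduced word. Each factor interchanges entries $\nu_j,\nu_l$ with $j<l$, and by hypothesis $s=\nu_l-\nu_j$ has $0\le\Re s<1$. On the Fourier mode $2m$ of the corresponding copy of $SO(2)$, this factor acts by
$$\pm\prod_{e=1}^{|m|}\frac{2e-1-s}{2e-1+s},$$
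which has modulus at most $1$. So $\mathcal M$ is a contraction of $L^2(K_H)$. ∎

Call an ordering of $\alpha$, together with numbers $R_k,T_k$ for $1\le k\le n$, *admissible* if
$$1\le R_k\le T_k,\qquad|\alpha_k-\alpha_{k+1}|\le T_k,\qquad\eta_1\le\dots\le\eta_n,\quad\text{where }\eta_k=R_k/T_k.\tag{4.3}$$
For such data put
$$V=\prod_{1\le j\le l\le n}(T_j+\dots+T_l).\tag{4.4}$$
Since $\sum\alpha_j=0$, all $\alpha_j$ and all $1/\eta_k$ are $O(V)$. Say that a relevant $\sigma$ *belongs* to the data if, for some ordering of its parameters,
$$|\beta_k-\alpha_k|\le R_k\quad(1\le k\le n),\qquad\theta_1\le\dots\le\theta_n.\tag{4.5}$$

**Proposition 4.6.** *For admissible data, with $\kappa_\sigma$ and $\theta_k$ taken in any ordering satisfying (4.5),*
$$\int_{\sigma\ \rm belongs}|\kappa_\sigma|^2\prod_k\eta_k^{2\theta_k}\,d\sigma\ \ll\ V^{1+\varepsilon}\prod_k\eta_k^{1/2}.$$

**Proof:** Put $\eta_N=1$, $S=\operatorname{diag}(\eta_1,\dots,\eta_N)$ and $\varphi=\varphi_{1,S}$. Let $\delta>0$ be small in terms of $n$. Fix a smooth $\omega\ge0$ supported in $[-1,1]$ with integral $1$. Define $v\in I(a)$, supported in $\bar BU$, by
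$$v(u)=\prod_{j<l}\epsilon_{jl}^{-1}\,\omega(u_{jl}/\epsilon_{jl}),\qquad\epsilon_{jl}=\frac{\delta}{T_j+\dots+T_{l-1}}.$$
Then $\|v\|^2\asymp V$. The Lie algebra acts by differential operators with polynomial coefficients, of degree at most one in $a$, so $\mathcal S(v)\ll V^{O(1)}$. By Proposition 2.7, (3.1), (3.2) and positivity, it suffices to prove that each $\sigma$ belonging to the data satisfies
$$\int_{M\backslash G}\varphi(g)\,Q_\sigma(g\cdot v)\,dg\ \gg\ |\kappa_\sigma|^2\prod_k\eta_k^{2\theta_k}.$$

Let $\Omega$ be the set of $g$ whose first $n$ columns differ entrywise by at most $\delta$ from those of the identity, and whose last column satisfies $|g_{jN}-\eta_j|\le\delta\eta_j$. It lies in a fixed compact subset of $G$, has volume $\asymp\prod\eta_k$, and $\varphi(g^{-1})=1$ on it. Choose a fixed compact, left $K_H$–invariant set $\Omega_0$ containing $\Omega^{-1}$. The integral over $M\backslash G$ is $\gg$ the integral of the same function over $\Omega_0$. By Lemma 4.2, it is therefore
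$$\gg|\kappa_\sigma|^2\int_{\Omega_0}\varphi(g)\,|\ell(g\cdot v)|^2\,dg\ \ge\ |\kappa_\sigma|^2\int_\Omega\Big|\int_Uv(u)\,\mathcal K(ug)\,du\Big|^2dg.$$

For $g\in\Omega$, both $\det g$ and $\Psi_k(g)$ are $1+O(\delta)$. Expanding $\Phi_k$ along its last column, and using $\eta_j\le\eta_k$ for $j<k$, gives
$$\Phi_k(g)=\eta_k(1+O(\delta)).$$
Now let $u$ lie in the support of $v$. A minor of $u$ on rows $1,\dots,k$, other than the principal one, involves a column $l>k$. The entries of that column in these rows are at most $\delta/T_k$. By the Cauchy–Binet formula, passing from $g$ to $ug$ changes $\Phi_k$ and $\Psi_k$ by $O(\delta/T_k)$. That is,
$$\frac{\Phi_k(ug)}{\Phi_k(g)}=1+O\Big(\frac\delta{R_k}\Big),\qquad\frac{\Psi_k(ug)}{\Psi_k(g)}=1+O\Big(\frac\delta{T_k}\Big).$$
The exponents of $\Phi_k$ and $\Psi_k$ in (4.1) are $O(R_k)$ and $O(T_k)$, respectively. Hence $\mathcal K(ug)=\mathcal K(g)(1+O(\delta))$, and for small $\delta$
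$$\Big|\int_Uv(u)\,\mathcal K(ug)\,du\Big|^2\gg|\mathcal K(g)|^2\asymp\prod_k\eta_k^{2\theta_k-1}.$$
Integration over $\Omega$ completes the proof. ∎

We can now state the main result.

**Theorem 4.7.** *Let $F$ be a tempered Hecke–Maass form on $GL_{n+1}$, and let the data be admissible. Let $\mathcal F$ be the set of pairs $(f,t)$, with $f$ a tempered Hecke–Maass form on $GL_n$, such that $|\beta_k-\alpha_k|\le R_k$ for all $k$ in some ordering of $\beta$. Then*
$$\sum_f\int_{(f,t)\in\mathcal F}|L(\tfrac12+it,F\times f)|^2\,dt\ \ll_{n,\varepsilon}\ \prod_{j\le l}(T_j+\dots+T_l)^{1+\varepsilon}\ \prod_k\Big(\frac{R_k}{T_k}\Big)^{1/2}.$$

**Proof:** Keep only the tempered cuspidal terms in Proposition 4.6, and use (3.5). The parameters of these $f$ are $O(V)$, so $\varrho(f)\ll V^\varepsilon$ by (2.6). ∎

To obtain (1.4), order $\alpha$ increasingly and take $R_k=T_k=1+\alpha_{k+1}-\alpha_k$. To obtain (1.5), take $R_k=T_k=3T$. More generally, with all $T_k\asymp T$ the bound is $T^{n^2/2+\varepsilon}(R_1\cdots R_n)^{1/2}$. For $F$ in generic position this is, up to $T^\varepsilon$, the square root of the largest conductor allowed by the windows.

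## §5. Restriction norms

Fix $c_0>0$, on which implied constants may now depend. Assume that $T$ is large and
$$|\alpha_j|\le T,\qquad|\alpha_j-\alpha_l|\ge c_0T\quad(j\ne l).\tag{5.1}$$
By unitarity, a form whose parameters have distinct imaginary parts is tempered, so temperedness of $F$ is no longer a hypothesis.

Use the Hilbert–Schmidt norm on matrices, and let $B_r=\{g:\|g-1\|\le r\}$. Put $r_0=T^{-1/2}$. For a test function $\psi$ on strictly upper triangular matrices, let $v[\psi]\in I(a)$ be the vector supported in $\bar BU$ with $v[\psi](1+r_0X)=\psi(X)$. For $\psi$ in a bounded subset of $C_c^\infty$, we have $\|v[\psi]\|^2\ll r_0^d$ and $\mathcal S(v[\psi])\ll T^{O(1)}$. Let $\mathcal A$ be the set of diagonal matrices with entries in $[\frac12,2]$.

**Proposition 5.2.** *There are test functions $\psi_m$, lying in a bounded subset of $C_c^\infty$ independent of $F$, and numbers $c_m\ge0$ with $\sum c_m\ll1$, such that for all $g\in G$*
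$$\frac1{\operatorname{vol}B_{r_0}}\int_{B_{r_0}}Q(gg_1\cdot v^\circ)\,dg_1\ \le\ r_0^{-d}\sum_mc_m\int_K\int_{\mathcal A}Q(gkt\cdot v[\psi_m])\,dt\,dk.$$

**Proof:** See Appendix 2. ∎

**Theorem 5.3.** *Under (5.1), the estimate (1.6) holds.*

**Proof:** We have $B_rg_1^{-1}\subset B_{3r}$ for $g_1\in B_{r_0}$. By Proposition 5.2, it therefore suffices to show that
$$\frac1{\operatorname{vol}B_{3r}}\int_{B_{3r}}\int_K\int_{\mathcal A}Q(gkt\cdot v[\psi_m])\,dt\,dk\,dg\ \ll\ T^\varepsilon r_0^d.$$
We bound the density of the point $Mgkt$ in $M\backslash G$. Normalize pairs $(x,y)$ by $|x|=1$. The invariant measure is then surface measure in $x$ times Lebesgue measure on the hyperplane $xy=1$.

The point $Mg$ has density $O(r^{-2n})$, supported within $O(r)$ of the base point. Hence $Mgk$ has density $O(r^{-n})$, supported where $|x-{}^ty|\ll r$.

Fix $(x,y)$, and suppose that its translate by $t^{-1}$ lies in this support. Then $|y|\ll1$. Moreover, for all scalars $\mu$ within $r$ of $|xt^{-1}|$, the matrix $t'=\mu t$ satisfies
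$$|x_j/t_j'-t_j'y_j|\ll r\qquad(1\le j\le N).$$
The $j$th condition confines $t_j'\asymp1$ to a set of measure $\ll r/(r+|x_j|+|y_j|)$. By Fubini's theorem, the density of $Mgkt$ at $(x,y)$ is
$$\ll r^{-n}\cdot r^{-1}\prod_{j=1}^N\frac r{r+|x_j|+|y_j|}=\prod_{j=1}^N\frac1{r+|x_j|+|y_j|}.$$
Since it is supported where $|y|\ll1$, the density is $\ll\sum_S(\det S)^{-1}\varphi_{S,S}$. Here $S$ runs over the $O(\log^NT)$ diagonal matrices whose entries are powers of $2$ in $[r,1]$. By (3.1) and Proposition 2.7, each $S$ contributes $O(T^\varepsilon r_0^d)$. ∎

**Theorem 5.4.** *Under (5.1), the estimate (1.7) holds.*

**Proof:** We must bound $Q(v^\circ)=\int Q_\sigma(v^\circ)\,d\sigma$. Write $\langle s\rangle=1+|s|$. Suppose $\sigma$ belongs to some admissible data. By (3.4), (3.6) and Stirling's formula,
$$Q_\sigma(v^\circ)\ \asymp\ \Big(|\kappa_\sigma|^2\prod_k\eta_k^{2\theta_k}\Big)\cdot e^{-\pi\mathcal E/2}\,\mathcal C^{-1/2}\prod_kX_k^{\theta_k},\tag{5.5}$$
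where $\mathcal C=\prod_{j,k}\langle\alpha_j-\beta_k\rangle$,
$$\mathcal E=\sum_{j,k}|\alpha_j-\beta_k|-\sum_{j<l}|\alpha_j-\alpha_l|-\sum_{k<l}|\beta_k-\beta_l|,$$
$$X_k=\eta_k^{-2}\,\frac{\prod_{j\le k}\langle\alpha_j-\beta_k\rangle\prod_{l>k}\langle\beta_l-\beta_k\rangle}{\prod_{j>k}\langle\alpha_j-\beta_k\rangle\prod_{l<k}\langle\beta_l-\beta_k\rangle}.$$

As in [LLY], the exponent $\mathcal E$ detects interlacing. Put $m(s)=\#\{\alpha_j<s\}-\#\{\beta_k<s\}$. Counting the pairs separated by $s$ gives
$$\mathcal E=\int_{\mathbb R} m(s)(m(s)-1)\,ds.$$
Hence the increasing rearrangements satisfy
$$\alpha_{(k)}-\mathcal E\le\beta_{(k)}\le\alpha_{(k+1)}+\mathcal E.\tag{5.6}$$

Put $L=\log^2T$, and first consider $\sigma$ with $\mathcal E>L$. Let $Y$ be the least number $2^eT$, with $e\ge0$, that is at least $\max|\beta_k|$. Then $\sigma$ belongs to the data $R_k=T_k=4Y$. By (5.6), $\mathcal E\ge\max(L,Y/2-T)$. Proposition 4.6 and (5.5) bound the total contribution of these $\sigma$ by
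$$\sum_YY^{O(1)}e^{-\max(L,\,Y/2-T)}\ll1.$$

Now let $\mathcal E\le L$. Call $\beta_k$ *close* to $\alpha_j$ if $|\beta_k-\alpha_j|\le c_0T/3$. Each $\beta_k$ is close to at most one $\alpha_j$. By (5.6), at most two of the $\beta_k$ are close to a given $\alpha_j$. Let $q\le\lfloor n/2\rfloor$ be the number of $\alpha_j$ having two.

Match each $\alpha_j$ having a close $\beta_k$ with a nearest one. A parameter with $\theta_k\ne0$ has a partner with the same $\beta$ and the opposite $\theta$. By (5.6), both lie within $L$ of one $\alpha_j$. In this case, match the member with $\theta_k<0$.

Take all $T_k=4T$. For a matched $\beta_k$, let $R_k$ be the least number $2^eL$, with $e\ge0$, that is at least the distance to its match. For the others, let $R_k=4T$. List the parameters of $\sigma$ in this order:

- those with $\theta_k<0$, by increasing $\theta_k$;
- the other matched ones, by increasing $R_k$;
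- the unmatched ones, by increasing $\theta_k$.

Order $\alpha$ so that matched parameters have equal indices. These data are admissible, and $\sigma$ belongs to them. Only $O(\log^nT)$ sets of data occur, and each has $V\asymp T^{nN/2}$.

We claim that $X_k^{\pm1}\ll L^{O(1)}$ whenever $\theta_k\ne0$. The fraction defining $X_k$ has $n$ factors above and $n$ below. All are $\asymp T$, except the two coming from the partner and from the close $\alpha_j$, which lie between $1$ and $2L$. If $\theta_k<0$, both exceptional factors are in the numerator, and $\eta_k^{-2}\asymp T^2/L^2$. If $\theta_k>0$, one is above and one below, and $\eta_k=1$. This proves the claim.

Finally, by the choice of the $R_k$,
$$\mathcal C\gg L^{-n}\,T^{nN-q}\prod_k\eta_k.$$
By (5.5) and Proposition 4.6, the $\sigma$ with given data and given $q$ contribute $O(T^{q/2+\varepsilon})$. Summation completes the proof. ∎

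**Concluding remarks:** The last proof shows that the part of the spectrum with $q=0$ obeys the conjectured bound (1.2), Eisenstein series included. The loss in (1.7) comes only from two parameters of $\sigma$ approaching the same parameter of $F$. Theorem 4.7 accounts for one of the two resulting drops in the conductor. To prove (1.2) in generic position, one would have to account for the second as well.

## §Appendix 1. Counting pairs of lattice vectors

We use the following standard facts [C] about a unimodular lattice $\mathcal L$ of rank $N$, with successive minima $\lambda_1\le\dots\le\lambda_N$:
$$\prod_j\lambda_j\asymp1,\qquad\lambda_N\,\lambda_1(\mathcal L^*)\asymp1,\qquad\#\{\xi\in\mathcal L:|\xi|\le R\}\asymp\prod_{\lambda_j\le R}\frac R{\lambda_j}.$$
Regard $\operatorname{ht}$ as a function of lattices. It is invariant under scaling and duality, and is $\gg1$.

Suppose that a lattice $\mathcal L$ has a nonzero vector of length at most $R$, and that $\mathcal L^*$ has one of length $O(1/R)$. We claim that
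$$\#\{\xi\in\mathcal L:|\xi|\le R\}\ll\Big(\frac{R^N\operatorname{ht}(\mathcal L)}{\operatorname{covol}\mathcal L}\Big)^{1/2}.\tag{A.1}$$
By scaling, assume $\mathcal L$ unimodular. The hypotheses then say that $\lambda_1\le R\ll\lambda_N$. Let $m$ be the number of minima not exceeding $R$. If $m\le N/2$, the count is $\ll(R/\lambda_1)^{N/2}$. If $m>N/2$, it is
$$\asymp R^N\prod_{j>m}\frac{\lambda_j}R\ \ll\ R^N\Big(\frac{\lambda_N}R\Big)^{N/2}\asymp\Big(\frac R{\lambda_1(\mathcal L^*)}\Big)^{N/2}.$$
This proves (A.1).

To prove Proposition 2.3, assume $|\det g|=1$. A coset in (2.2) is determined by the pair $x=x(\gamma g)\in\mathbb Z^Ng$ and $y=y(\gamma g)\in g^{-1}\mathbb Z^N$. Consider the lattices
$$\mathcal L_1=\mathbb Z^NgS_1^{-1},\qquad\mathcal L_2=S_2^{-1}g^{-1}\mathbb Z^N.$$
Their covolumes are $1/\det S_1$ and $1/\det S_2$, and their heights are $\operatorname{ht}(gS_1^{-1})$ and $\operatorname{ht}(gS_2)$.

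Sort the pairs counted by $\text{Pé}(g)$ according to the power $R$ of $2$ with $R/2<|xS_1^{-1}|\le R$. Then $|S_2^{-1}y|\le2C/R$. If such a pair exists, the nonzero vectors $S_1y\in\mathcal L_1^*$ and $xS_2\in\mathcal L_2^*$ satisfy
$$|S_1y|\le|S_2^{-1}y|\le2C/R,\qquad|xS_2|\le|xS_1^{-1}|\le R,$$
because the entries of $S_1,S_2$ are at most $1$. So (A.1) applies to $\mathcal L_1$ with radius $R$, and to $\mathcal L_2$ with radius $2C/R$. The number of pairs with this $R$ is therefore
$$\ll\big(\det S_1S_2\cdot\operatorname{ht}(\mathcal L_1)\operatorname{ht}(\mathcal L_2)\big)^{1/2}.$$
Moreover, $\lambda_1(\mathcal L_1)\le R\le2C/\lambda_1(\mathcal L_1^*)$. Thus only $O(\log(2+\operatorname{ht}\mathcal L_1))$ values of $R$ occur. The inequality of arithmetic and geometric means now gives Proposition 2.3.

## §Appendix 2. Wave packets

Here we prove Proposition 5.2. Regard $\alpha$ as a diagonal matrix, and write $(X,Y)=\operatorname{tr}({}^tXY)$.

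The value $v^\circ(u)$ is the product over $k\le n$ of the norm of the wedge of the first $k$ rows of $u$, raised to the power $a_k-a_{k+1}-1$. Hence $v^\circ(1+r_0X)=\exp O(\|X\|^2)$. Fix a nonzero $\psi\ge0$ supported in a small ball about $0$. Then $\tau=\langle v[\psi],v^\circ\rangle$ satisfies $|\tau|\gg r_0^d$, and
$$v^\circ=\tau^{-1}\int_Kk\cdot v[\psi]\,dk.$$

For bounded $X$ and $\|Y\|\le2$, factor
$$(1+r_0X)(1+r_0Y)=p\,(1+r_0X'),$$
with $p\in\bar B$ and $X'$ strictly upper triangular. Both $X'$ and $r_0^{-2}(\log p_{jj}-r_0Y_{jj})$ are smooth functions of $(r_0,X,Y)$, including at $r_0=0$. Since $|\alpha_j|\le r_0^{-2}$, it follows that
$$(1+r_0Y)\cdot v[\psi]=e^{ir_0(\alpha,Y)}\,v[\psi_Y],$$
where $\psi_Y(X)$ has bounded support in $X$, and all its derivatives in $X,Y$ are bounded independently of $F$. Multiply by a cutoff in $Y$ and expand in a Fourier series. For $\|Y\|\le1$ this gives
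$$\psi_Y=\sum_me^{i(m,Y)}\chi_m,$$
summed over integer matrices $m$, with $\chi_m$ rapidly decreasing in $C_c^\infty$. Consequently, for $\|Y\|\le1$,
$$(1+r_0Y)\cdot v^\circ=\tau^{-1}\sum_m\int_Ke^{i(k(r_0\alpha+m)k^{-1},\,Y)}\;k\cdot v[\chi_m]\,dk.$$

Apply $g$, then the form $Q$, and average over $Y$. Separate the values of $m$ by the Cauchy–Schwarz inequality. Majorize the indicator of the unit ball by a non-negative Schwartz function whose Fourier transform is supported in the unit ball. After the square is opened, $k$ and $k'$ interact only when
$$r_0\,\|k\alpha k^{-1}-k'\alpha k'^{-1}\|\le1+2\|m\|.$$
By (5.1), this forces the off-diagonal entries of $k'^{-1}k$ to be $O((1+\|m\|)r_0)$. Since $\dim K=d$, for each $k$ the set of such $k'$ has measure $O((1+\|m\|)^dr_0^d)$. Schur's test gives
$$\frac1{\operatorname{vol}B_{r_0}}\int_{B_{r_0}}Q(gg_1\cdot v^\circ)\,dg_1\ \ll\ r_0^{-d}\sum_m(1+\|m\|)^{d+N^2+1}\int_KQ(gk\cdot v[\chi_m])\,dk.$$

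It remains to insert the average over $\mathcal A$. For positive diagonal $t$, put $e(t)=\prod_jt_j^{a_j+j-(N+1)/2}$. Then
$$e(t)^{-1}\,t\cdot v[\chi]=v[\chi^t],\qquad\chi^t(X)=\chi(t^{-1}Xt).$$
Apply the Sobolev inequality on $\mathcal A$ to the Hilbert space valued function
$$t\mapsto e(t)^{-1}F_{gkt\cdot v[\chi]}\big|_H.$$
Its derivatives in the variables $\log t_j$ have the same shape, with $\chi$ replaced by $D\chi$ for differential operators $D$ independent of $F$. Since $|e(t)|\asymp1$ on $\mathcal A$,
$$Q(gk\cdot v[\chi])\ll\sum_D\int_{\mathcal A}Q(gkt\cdot v[D\chi])\,dt,$$
with $D$ in a fixed finite set. Take $\chi=\chi_m$, and rescale each $D\chi_m$ by a sufficiently large fixed power of $1+\|m\|$. By the rapid decay of the $\chi_m$, the rescaled functions form a bounded set and the resulting coefficients are summable. This proves Proposition 5.2.
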